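\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\renewcommand{\P}{\mathbb P}
\newcommand{\sO}{\mathcal O}
\newcommand{\gothN}{\mathfrak N}
\newcommand{\MBM}{\mathrm{MBM}}
\newcommand{\Mon}{\operatorname{Mon}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
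\newtheorem{setup}[subsection]{Setup}
\numberwithin{equation}{section}

\title{Maximal contractions of symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible symplectic manifold is deformation equivalent to a symplectic resolution of a projective variety which is either rigid, in the sense that $b_2=3$, or a finite quotient of an abelian variety. In fact, every sequence of locally trivial deformations and birational contractions can be continued until one of these two cases is reached. Nothing is assumed about the dimension or the deformation type. The main tool is an exact identity for Ricci-flat metrics: a nonnegative energy attached to a harmonic $(1,1)$-form is an eigenfunction of the Laplacian along hyperbolic $3$-spaces in the space of hyperk\"ahler metrics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
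\tableofcontents

\section{Introduction}

The global Torelli theorem \cite{V13,Ma11} and the description of the K\"ahler cone by Amerik--Verbitsky \cite{AV15} encode the birational geometry of an irreducible symplectic manifold in a lattice and a set of negative vectors, the MBM classes. Bakker and Lehn \cite{BL21} extended this picture to singular varieties $X$ with an \emph{irreducible symplectic resolution}, that is, a resolution $\pi:Y\to X$ by an irreducible symplectic manifold. These theorems describe what happens at a wall of the K\"ahler cone, but they do not produce any walls. For the known deformation types, the walls are found by explicit geometry.

For arbitrary deformation types, recent progress has come from Lagrangian fibrations. The SYZ theorem \cite{EM26}, together with \cite{EFGMS}, gives finiteness of deformation types with $b_2\geq5$ in each dimension, and Fu--Wang--Zheng \cite{FWZ} use it to prove $b_2\leq23$ in dimensions at least $20$. In this article we study the other kind of morphism which a symplectic variety can have, namely birational contractions.

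Each contraction lowers $b_2$, so the process of deforming and contracting must stop. It certainly stops at a variety with $b_2=3$. We call such a variety \emph{rigid}, because it has no polarized locally trivial deformations; examples are given in \cite[Remark 5.10]{BL21}. The process also stops at a \emph{torus quotient}, by which we mean the quotient of an abelian variety by a finite group acting freely in codimension one. A Kummer surface $A/\pm1$, which has $b_2=6$, is the simplest case. Our main result says that it stops nowhere else.

\begin{theorem}[See Section \ref{sec contractions}]\label{intro main}
Let $\pi:Y\to X$ be an irreducible symplectic resolution of a projective variety. Then $\pi$ can be deformed, with $X$ deforming locally trivially, to a resolution $\pi':Y'\to X'$ such that $X'$ admits a birational morphism onto a normal projective variety $Z$ which is rigid or a torus quotient.
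\end{theorem}

Taking $X=Y$ gives a structure theorem for smooth varieties.

\begin{corollary}\label{intro smooth}
Every irreducible symplectic manifold is deformation equivalent to a symplectic resolution $Y'\to Z$ of a rigid symplectic variety or of a torus quotient. The contracted curves span a subspace of codimension $3$, $4$ or $6$ in $H_2(Y',\Q)$.
\end{corollary}

Thus all but at most six dimensions of the second homology come from resolving the singularities of a single variety. The essential step is the existence of walls on singular varieties. As in \cite[Section 5]{BL21}, we say that $X$ \emph{has an MBM class} if the orthogonal projection of some MBM class of $Y$ to $H^2(X,\Q)$ has negative square. The class need not be of type $(1,1)$ on $Y$ itself.

\begin{theorem}[See Section \ref{sec torus}]\label{intro mbm}
Let $\pi:Y\to X$ be an irreducible symplectic resolution of a projective variety with $b_2(X)\geq4$. If $X$ has no MBM class, then $X$ is a torus quotient.
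\end{theorem}

For K3 surfaces, Borcherds--Katzarkov--Pantev--Shepherd-Barron \cite{BKPS} forced the appearance of special classes in families by means of an automorphic form. Their construction starts from the K3 lattice, and we know neither the lattice nor its MBM classes. We therefore extract an automorphic function from the Ricci-flat metrics themselves.

Let $T\subset H^2(Y,\R)$ be a subspace of signature $(3,1)$, and let $\HH\subset T$ be the associated hyperbolic $3$-space. A point $x\in\HH$ determines a positive $3$-space $x^\perp\subset T$. We call $x$ a \emph{wall} if this $3$-space is orthogonal to an MBM class. If $x$ is not a wall, then $x^\perp$ is the period of a hyperk\"ahler metric, and $x$ is represented by a harmonic form $\eta$. In Definition \ref{def W} we introduce an energy $W(x)\geq0$ which vanishes exactly when $|\eta|$ is constant.

\begin{theorem}[See Theorems \ref{theorem eigen} and \ref{theorem series}]\label{intro eigen}
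Away from the walls we have $\Delta_{\HH}W=15\,W$. If $T$ is rational and is not orthogonal to any MBM class, then there are constants $c_y\geq0$ such that
\[
W(x)=\sum_{y\ \mathrm{wall}}c_y\,\frac{e^{-4d(x,y)}}{\sinh d(x,y)}.
\]
\end{theorem}

The eigenvalue does not depend on the dimension of $Y$. To deduce Theorem \ref{intro mbm}, we choose $T$ inside $H^2(X,\R)$ and tilt it slightly, so that it parametrizes smooth metrics on $Y$. If $X$ has no MBM class, the functions $W$ subconverge to a nonnegative eigenfunction on all of $\HH$. An estimate for Monge--Amp\`ere energies shows that this limit grows too slowly to be nonzero, and its vanishing forces the metric on $X^\reg$ to be flat.

Several ingredients have precedents. The idea that products of harmonic forms should detect rational curves is due to Huybrechts \cite{Hu01}. For K3 sigma models, differential equations and automorphic formulas for a related quartic coupling appear in the physics literature \cite{KOP,LSWY}. The connection in Lemma \ref{lemma connection} is a higher-dimensional version of one used by Donaldson \cite{Do17}, and Lemma \ref{lemma parts} is a computation in the quaternionic calculus of \cite{AlV}. The final passage to flatness is modeled on the proofs of Kummer rigidity by Filip--Tosatti \cite{FT21} and Jang \cite{Ja24}.

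Two limitations should be stated. We prove nothing about the rigid varieties themselves; in particular we do not decide whether a smooth one exists, or whether there are finitely many deformation types of them. Moreover, we differentiate families of Ricci-flat metrics, and for this we need the symplectic resolution.

\subsection*{Outline}
Section \ref{sec periods} collects what we need about periods and contractions. In Section \ref{sec eigen} we prove the eigenvalue equation, and in Section \ref{sec estimates} we bound $W$ as the metrics degenerate to $X$. These two sections contain the main work. Theorems \ref{intro mbm} and \ref{intro eigen} are completed in Section \ref{sec torus}, and Theorem \ref{intro main} in Section \ref{sec contractions}.

\subsection*{Notation and Conventions}
Irreducible symplectic manifolds have complex dimension $2n$. A \emph{contraction} is a birational morphism onto a normal projective variety. Laplacians are $\Delta=\div\operatorname{grad}$, and $p_j$ is the $j$-th elementary symmetric polynomial.

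\section{Periods, chambers, and contractions}\label{sec periods}

In this section we recall known results and describe the K\"ahler cones which occur when $X$ has no MBM class.

Fix an irreducible symplectic manifold, its Beauville--Bogomolov--Fujiki lattice $(\Lambda,q)$, and a component $\gothN$ of the marked moduli space. Let $\Mon\subset\mathrm O(\Lambda)$ be the monodromy group, and let $\MBM\subset\Lambda$ be the $\Mon$-invariant set of primitive MBM classes. These are the primitive negative classes $\delta$ such that, for one and hence every period orthogonal to $\delta$, the hyperplane $\delta^\perp$ supports a facet of the K\"ahler cone of some point of $\gothN$ with that period \cite{AV15}.

For $L\subset\Lambda_\Q$ of signature $(3,k)$, we regard the period domain $\Omega_L$ as the space of oriented positive planes $\sigma\subset L_\R$. The choice of $\gothN$ orients all positive $3$-spaces. The \emph{positive cone} of $\sigma$ consists of the positive vectors $a\perp\sigma$ for which $\R a\oplus\sigma$ is positively oriented.

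\begin{theorem}\label{theorem known}
The following hold.
\begin{enumerate}
\item\label{known torelli} The group $\Mon$ has finite index in $\mathrm O(\Lambda)$. Taking K\"ahler cones identifies the points of $\gothN$ over $\sigma$ with the chambers into which the hyperplanes $\delta^\perp$, for $\delta\in\MBM\cap\sigma^\perp$, divide the positive cone. An element of $\Mon$ which preserves $\sigma$ and a chamber is induced by an automorphism.
\item\label{known bounded} If $\operatorname{rk}\Lambda\geq5$, then $q$ is bounded on $\MBM$. Hence, given a compact set of positive $3$-spaces, only finitely many $\delta\in\MBM$ are orthogonal to one of them.
\item\label{known syz} Nef line bundles on irreducible symplectic manifolds are semiample.
\item\label{known deform} Let $\pi:Y\to X$ be a contraction of $Y\in\gothN$. Then $L=H^2(X,\Q)$ is the annihilator of the contracted curves, and $L^\perp$ is negative definite. Over a neighborhood of the period of $Y$ in $\Omega_L$, the map $\pi$ deforms to a morphism $\mathscr Y\to\mathscr X$ which contracts exactly the curves annihilated by $L$, and $\mathscr X$ is a locally trivial deformation of $X$.
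\end{enumerate}
\end{theorem}

For \eqref{known torelli} see \cite{V13}, \cite[Theorems 1.3 and 5.16]{Ma11} and \cite[Theorems 1.17 and 1.19]{AV15}. Part \eqref{known bounded} is proved in \cite{AV20}, and \eqref{known syz} is \cite[Theorem 1.1]{EM26}. Part \eqref{known deform} is \cite[Lemma 3.5, Propositions 4.3 and 4.5]{BL21}; since $X$ is projective, no condition on $b_2(X)$ is required.

\begin{setup}\label{setup}
Let $\pi:Y\to X$ be a contraction of $Y\in\gothN$ such that $b_2(X)\geq4$ and $X$ has no MBM class. Put $L=H^2(X,\Q)$. The hypothesis says:
\begin{equation}\label{eq star}
\text{every $\delta\in\MBM$ orthogonal to a positive $3$-space in $L_\R$ lies in $L^\perp$.}
\end{equation}
If $\operatorname{rk}\Lambda=4$, this means that $\MBM$ is empty, so the finiteness in Theorem \ref{theorem known}\eqref{known bounded} holds in all cases. Let $\kappa\in L^\perp$ be the projection of an ample class of $Y$. Then $q(\kappa,\delta)\neq0$ for all $\delta\in\MBM\cap L^\perp$. For $\sigma\in\Omega_L$, let $C_\sigma$ be the intersection of the positive cone of $\sigma$ with $L_\R$.
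\end{setup}

\begin{lemma}\label{lemma chamber}
In Setup \ref{setup}, there is a continuous section $\sigma\mapsto Y_\sigma$ of the period map over $\Omega_L$ which passes through $Y$ and has the following properties.
\begin{enumerate}
\item For $a\in C_\sigma$ and small $\eps>0$, the class $a+\eps\kappa$ is K\"ahler on $Y_\sigma$.
\item Every class in $\overline{C_\sigma}$ is nef on $Y_\sigma$. A curve which has degree zero on some class of $C_\sigma$ is annihilated by $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq star}, a class $\delta\in\MBM\cap\sigma^\perp$ either has constant nonzero sign on $C_\sigma$ or lies in $L^\perp$. Hence the classes $a+\eps\kappa$ lie in a single chamber, which defines $Y_\sigma$. By local finiteness, the permissible range of $\eps$ is locally uniform in $(\sigma,a)$. Continuity then follows from the openness of the K\"ahler condition. The section passes through $Y$, because the sum of an ample class of $X$ and a small ample class of $Y$ is K\"ahler. For (2), let $\eps\to0$ and use that $C_\sigma$ is open in $L_\R\cap\sigma^\perp$.
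\end{proof}

\section{An eigenfunction on the space of metrics}\label{sec eigen}

In this section we define $W$ and prove the eigenvalue equation. The equation will express the fact that a certain fiber integral of closed forms is closed. Setup \ref{setup} plays no role here.

\subsection{Slices}
A \emph{slice} is a subspace $T\subset\Lambda_\R$ of signature $(3,1)$, together with a sheet $\HH$ of the hyperboloid $\{q=-1\}\subset T$. The tangent space of $\HH$ at $x$ is the positive $3$-space $P_x=x^\perp\cap T$. Let $\HH^\circ\subset\HH$ be the set of points which are not walls.

Let $x\in\HH^\circ$, and let $e_1,e_2,e_3$ be an oriented orthonormal basis of $P_x$. By Theorem \ref{theorem known}\eqref{known torelli} and Yau's theorem, there is a unique marked hyperk\"ahler manifold $(M,g,I_1,I_2,I_3)$ belonging to $\gothN$ whose K\"ahler forms $\omega_i=g(I_i\cdot,\cdot)$ have classes $e_i$. Here $I_1I_2=I_3$. A change of basis only rotates the $I_i$. By the local Torelli theorem and the implicit function theorem, $\HH^\circ$ is open and these metrics locally form a smooth family over it. Let $\mu$ be the volume form of $g$, scaled to have mass one.

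For $a\in T$ we write $a=a_0x+\sum a_ie_i$, so that $\sum_{i\geq1} a_i^2=q(a)+a_0^2$. The harmonic representative of $a$ is
\[
h_a=a_0\eta+\textstyle\sum a_i\omega_i ,
\]
where $\eta=g(E\cdot,\cdot)$ is the harmonic representative of $x$. Since $x$ is of type $(1,1)$ for each $I_i$, the skew endomorphism $E$ commutes with the $I_i$. Each tangent space of $M$ is therefore an orthogonal sum of $E$-invariant quaternionic lines $V_1,\dots,V_n$. On $V_l$ the form $\eta$ is anti-self-dual and $-E^2$ is a scalar $1+u_l\geq0$. It follows that
\begin{equation}\label{eq top}
h_a^{2n}=\prod_{l=1}^n\bigl(q(a)-a_0^2u_l\bigr)\,\omega_1^{2n}.
\end{equation}
Comparison with the Fujiki relation gives $\int p_1(u)\mu=0$. We can thus define a function $\psi$ on $M$ by
\[
\Delta_g\psi=2\textstyle\sum_l u_l,\qquad \int\psi\,\mu=0 .
\]
Put $v=\operatorname{grad}\psi$, and let $v_l$ be its component in $V_l$. For any function $f$, put $d_if=g(I_i\operatorname{grad}f,\cdot)$. This form is coclosed, and $dd_1f=2\sqrt{-1}\,\partial\bar\partial f$ with respect to $I_1$.

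\begin{definition}\label{def W}
Define functions $N_1,\dots,N_n$ and $W$ on $\HH^\circ$ by
\begin{gather*}
\sum_{j=1}^nN_j\tau^{j-1}=\int_M\sum_l|v_l|^2\prod_{m\neq l}(1+\tau u_m)\,\mu,\\
W=\sum_{j=1}^n\beta_jN_j,\qquad \beta_j=\int_0^1\tau^{j-1}(\tau-\tau^2)^{3/2}\,d\tau .
\end{gather*}
\end{definition}

For $0\leq\tau\leq1$ we have $1+\tau u_m\geq1-\tau$. Hence there is a constant $c(n)>0$ with
\begin{equation}\label{eq positive}
W\geq c(n)\int_M|d\psi|^2\mu .
\end{equation}
In particular $W\geq 0$, with equality exactly when $|\eta|$ is constant.

\subsection{Variation along a geodesic}\label{sect geodesic}
Consider the geodesic $x(t)=\cosh t\,x+\sinh t\,e_1$. As long as it stays in $\HH^\circ$, the corresponding metrics live on the fixed complex manifold $(M,I_1)$. The forms $\omega_2$, $\omega_3$ and $\mu$ are constant, and $\omega_1$ is the Ricci-flat form $\omega(t)$ in the class $\cosh t\,e_1+\sinh t\,x$. We denote $t$-derivatives by primes, and we write $H$ for the Hessian of $\psi$, viewed as an endomorphism.

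\begin{lemma}\label{lemma geodesic}
We have $\omega'=\eta$ and $\eta'=\omega+dd_1\psi$. For fixed $a\in T$ we have $h_a'=a_0\,dd_1\psi$. Moreover,
\begin{equation}\label{eq hessian}
-E^2=1+\tfrac12\Bigl(H+\sum_iI_i^{-1}HI_i\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Since $\omega^{2n}$ is constant, $\omega'$ is a closed primitive $(1,1)$-form. It is therefore harmonic, and so equal to $\eta$. The form $\eta'-\omega$ is exact, so it equals $dd_1f$ for a function $f$ of mean zero. Let $H_f$ be the Hessian of $f$.

Write $g(t)=g(A_t\cdot,\cdot)$. As $\omega_2$ is constant, the second complex structure at time $t$ is $A_t^{-1}I_2$. Its square is $-1$, which means that $A_tI_2^{-1}A_tI_2=1$. At $t=0$ we have $A'=-I_1E$, which anticommutes with $I_2$, and $A''=1+H_f+I_1^{-1}H_fI_1$. Differentiating twice gives
\[
A''+I_2^{-1}A''I_2=2(A')^2=-2E^2 .
\]
This is \eqref{eq hessian} with $f$ in place of $\psi$. Its trace reads $\Delta_gf=2\sum u_l$, so $f=\psi$. The formula for $h_a'$ follows from $a_0'=-a_1$ and $a_1'=-a_0$.
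\end{proof}

\begin{lemma}\label{lemma parts}
For $1\leq j\leq n$ we have $N_j=-2j\int_M\psi\,p_j(u)\,\mu$.
\end{lemma}

\begin{proof}
We work with the complex structure $I_1$. Let $\sigma=\omega_2+\sqrt{-1}\,\omega_3$ and $\theta=\iota_v\sigma$. Then $\partial\theta$ is the $(2,0)$-part of $\mathcal L_v\sigma=\sigma(H\cdot,\cdot)+\sigma(\cdot,H\cdot)$. Only the $I_1$-linear part $H_1=\frac12(H+I_1^{-1}HI_1)$ contributes, and we get $\partial\theta=\sigma\bigl((H_1+I_2^{-1}H_1I_2)\cdot,\cdot\bigr)$. By \eqref{eq hessian} this is $\sum u_l\sigma_l$, where $\sigma_l=\sigma|_{V_l}$.

Put $\sigma_\tau=\sigma+\tau\,\partial\theta$, so that $\sigma_\tau^n=\prod(1+\tau u_l)\,\sigma^n$. By Stokes' theorem,
\[
\frac{d}{d\tau}\int\psi\,\sigma_\tau^n\wedge\bar\sigma^n=-n\int\partial\psi\wedge\theta\wedge\sigma_\tau^{n-1}\wedge\bar\sigma^n .
\]
Only the restrictions of $\partial\psi\wedge\theta$ to the $V_l$ contribute on the right, and these are $\frac12|v_l|^2\sigma_l$. Comparing coefficients of $\tau^{j-1}$ gives the claim.
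\end{proof}

\subsection{Forms on the total space}
Let $p:\mathscr M\to B$ be the family of metrics over a small ball $B\subset\HH^\circ$. Choose an oriented orthonormal frame $e_1,e_2,e_3$ on $B$. From now on, $(i,j,k)$ denotes a cyclic permutation of $(1,2,3)$ whenever the three letters occur together. For $a\in T$, put $m_i=a_0\,d_i\psi$.

\begin{lemma}\label{lemma connection}
There is a connection on $\mathscr M\to B$ for which the horizontal lifts $X_i$ of the $e_i$ satisfy $\mathcal L_{X_i}h_a=dm_i$ for all $a\in T$. Here both sides are regarded as forms on the fibers.
\end{lemma}

\begin{proof}
For $e\in P_x$, we look for a lift $X_e$ along the fiber over $x$ such that $\mathcal L_{X_e}h_a=a_0\,d\iota_vh_e$ for all $a$. Suppose that $e$ is a unit vector, and complete it to an oriented basis. Along the geodesic in the direction $e$, the first complex structure has constant period. By the local Torelli theorem this family of complex manifolds is trivial, and Lemma \ref{lemma geodesic} provides the lift.

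Two such lifts differ by a vector field which preserves all the $\omega_i$. This is a Killing field, so it vanishes. Thus $X_e$ is unique, and hence linear in $e$. It depends smoothly on $x$, because the operator $V\mapsto(\mathcal L_V\omega_i)_i$ is injective and has injective symbol.
\end{proof}

\begin{lemma}\label{lemma extension}
There are $2$-forms $\tilde h_a$ on $\mathscr M$, linear in $a\in T$, such that $\tilde h_a$ restricts to $h_a$ on the fibers, $d\tilde h_a$ is pulled back from $B$, and
\[
\tilde h_a(X_i,V)=m_i(V),\qquad \tilde h_a(X_i,X_j)=-a_k\psi+a_0f_k .
\]
Here $V$ is any vertical vector, and the functions $f_k$ do not depend on $a$.
\end{lemma}

\begin{proof}
Define $\tilde h_a$ by its restriction to the fibers, by the first formula, and by $\tilde h_a(X_i,X_j)=c_k(a)$ for functions $c_k(a)$ yet to be chosen. By Lemma \ref{lemma connection}, $d\tilde h_a$ vanishes whenever two of its arguments are vertical. Since $d\tilde h_a$ is closed, the form $d\tilde h_a(X_i,X_j,\cdot)$ is then closed on each fiber. As $b_1(M)=0$, there is a unique choice of $c_k(a)$ with mean zero on the fibers which makes this form vanish. With this choice $d\tilde h_a$ is horizontal and closed, so it is a pullback.

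It remains to compute $c_k(a)$ over a point $x$ when $a\in P_x$, that is, when $a_0=0$. We may assume that the frame is parallel at $x$. Then $F=[X_i,X_j]$ is vertical over $x$, and the condition on $c_k(a)$ reads
\[
dc_k(a)=\iota_Fh_a-\mathcal L_{X_i}m_j+\mathcal L_{X_j}m_i=\iota_Fh_a+a_i\,d_j\psi-a_j\,d_i\psi .
\]
In the second equality we used $e_i(a_0)=-a_i$. Put $c=c_k(e_k)$. Taking $a=e_k$ gives $F=-I_k\operatorname{grad}c$. Taking $a=e_i$ and $a=e_j$ then gives
\[
dc_k(e_i)=d_j(c+\psi),\qquad dc_k(e_j)=-d_i(c+\psi).
\]
These forms are exact and coclosed, so they vanish. Hence $c=-\psi$ and $c_k(e_i)=c_k(e_j)=0$. The lemma follows with $f_k=c_k(x)$.
\end{proof}

\begin{theorem}\label{theorem eigen}
On $\HH^\circ$ we have $\Delta_\HH W=15\,W$.
\end{theorem}

\begin{proof}
Consider the $2$-form $p_*(\tilde h_a^{2n+1})$ on $B$, divided by the constant $(2n+1)\int\omega_1^{2n}$. Let $\xi_a$ be the corresponding vector field. By Lemma \ref{lemma extension} and the Fujiki relation,
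\begin{equation}\label{eq divergence}
\div\xi_a=q(a)^n\rho(a)\qquad\text{with $\rho(a)$ linear in $a$.}
\end{equation}
The $k$-th component of $\xi_a$ is
\[
\Bigl(\int\omega_1^{2n}\Bigr)^{-1}\int_M\Bigl((-a_k\psi+a_0f_k)\,h_a^{2n}-2n\,m_i\wedge m_j\wedge h_a^{2n-1}\Bigr).
\]
In the last term only the restrictions of $m_i\wedge m_j$ to the $V_l$ contribute. On $V_l$ the forms $\omega_1,\omega_2,\omega_3$ are self-dual and $\eta$ is anti-self-dual. This gives
\[
2n\,m_i\wedge m_j\wedge h_a^{2n-1}=a_0^2\sum_l\bigl(a_k|v_l|^2-a_0\,\eta(I_iv_l,I_jv_l)\bigr)\prod_{m\neq l}\bigl(q(a)-a_0^2u_m\bigr)\,\omega_1^{2n}.
\]
Write $\vec a=\sum a_ie_i$. Together with \eqref{eq top}, we obtain
\[
\xi_a=\sum_{r=0}^nq(a)^{n-r}a_0^{2r}\bigl(A_r\,\vec a+a_0B_r\bigr),
\]
where the functions $A_r$ and the vector fields $B_r$ on $B$ are independent of $a$. We have $A_0=0$, and by Lemma \ref{lemma parts},
\begin{equation}\label{eq A}
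A_r=(-1)^r\Bigl(N_r-\int\psi\,p_r(u)\mu\Bigr)=(-1)^r\,\frac{2r+1}{2r}\,N_r\qquad(r\geq1).
\end{equation}

For fixed $a$ we have on $\HH$ the identities
\[
\operatorname{grad}a_0=-\vec a,\qquad \div\vec a=-3a_0,\qquad |\vec a|^2=q(a)+a_0^2 .
\]
Setting $A_{n+1}=0$, we therefore find
\begin{align*}
\div\xi_a=\sum_{r=0}^nq(a)^{n-r}a_0^{2r}\Bigl(&\bigl\langle\operatorname{grad}A_r-(2r+1)B_r,\ \vec a\bigr\rangle\\
&+a_0\bigl(\div B_r-(2r+3)A_r-(2r+2)A_{r+1}\bigr)\Bigr).
\end{align*}
At each point of $B$, the polynomials $q(a)^{n-r}a_0^{2r}a_s$ with $0\leq r\leq n$ and $0\leq s\leq3$ are linearly independent. By \eqref{eq divergence}, all coefficients with $r\geq1$ must vanish. Eliminating $B_r$ gives
\[
\Delta_\HH A_r=(2r+1)\bigl((2r+3)A_r+(2r+2)A_{r+1}\bigr).
\]
By \eqref{eq A}, and with $N_{n+1}=0$, this says that
\[
\Delta_\HH N_r=(2r+1)(2r+3)N_r-2r(2r+3)N_{r+1}.
\]
The recursion for the beta function gives $(2r+1)\beta_{r-1}=2(r+3)\beta_r$. Hence the coefficient of $N_r$ in $\Delta_\HH W$ is
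\[
\bigl((2r+1)(2r+3)-4(r-1)(r+3)\bigr)\beta_r=15\beta_r .\qedhere
\]
\end{proof}

\section{Estimates near the singular variety}\label{sec estimates}

The definition of $W$ involves derivatives of the metric, which we do not control when $Y$ degenerates to $X$. In this section we show that $W$ can nevertheless be bounded in terms of K\"ahler potentials alone. We will repeatedly use Harnack's inequality for nonnegative solutions of $\Delta_\HH F=15F$.

\begin{proposition}\label{prop energy}
In the notation of Section \ref{sect geodesic}, suppose that $x(t)\in\HH^\circ$ for $|t|\leq\tau$. Let $\omega_*$ be a Ricci-flat K\"ahler form on $(M,I_1)$. Assume that the classes of $\omega(\pm\tau)$ contain smooth $(1,1)$-forms $\theta_\pm$ with $0\leq\theta_\pm\leq K\omega_*$. Then
\[
\int_{-\tau/2}^{\tau/2}W(x(t))\,dt\leq CK,
\]
where $C$ depends only on $n$, on $\tau$, and on a lower bound for the Green function of $\omega_*$.
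\end{proposition}

\begin{proof}
Let $\Pi$ be the plane spanned by $x$ and $e_1$. Extend $\theta_\pm$ linearly to representatives $\theta_a$ of all $a\in\Pi$. At time $t$, write $h_a=\theta_a+dd_1\varphi_{a,t}$ with $\int\varphi_{a,t}\,\mu=0$. Lemma \ref{lemma geodesic} gives $\partial_t\varphi_{a,t}=a_0\psi$.

Apply \eqref{eq top} to $a+be_2$ and compare coefficients of $b^{2n-2j}$. This shows that, for a suitable positive multiple $\Theta_j$ of $(\sigma\wedge\bar\sigma)^{n-j}$,
\[
h_a^{2j}\wedge\Theta_j=p_j\bigl(q(a)-a_0^2u_1,\dots,q(a)-a_0^2u_n\bigr)\,\mu\qquad(a\in\Pi).
\]
For $1\leq j\leq n$, consider the Monge--Amp\`ere energy
\[
\mathscr E_j(a,t)=\frac1{2j+1}\sum_{r=0}^{2j}\int_M\varphi_{a,t}\;h_a^r\wedge\theta_a^{2j-r}\wedge\Theta_j .
\]
It is a homogeneous polynomial of degree $2j+1$ in $a$. The usual variation formula and Lemma \ref{lemma parts} give
\begin{equation}\label{eq variation}
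\partial_t\mathscr E_j(a,t)=\int_Ma_0\psi\,h_a^{2j}\wedge\Theta_j=\sum_{i=1}^j\lambda_{ij}\,q(a)^{j-i}a_0^{2i+1}N_i(x(t)),
\end{equation}
where the $\lambda_{ij}$ depend only on $n$, and $\lambda_{jj}\neq0$.

Now take $a=[\omega(s)]$ with $|s|\leq\tau$, and put $\mathscr E_j(s)=\mathscr E_j(a,s)$. We first bound this function. We have $0\leq\theta_a\leq K\omega_*$. Write $\varphi=\varphi_{a,s}$ and $S=\sup\varphi$. Green's formula for $\omega_*$ gives $S\leq CK$. The numbers
\[
\int_M(S-\varphi)\,\omega(s)^r\wedge\theta_a^{2j-r}\wedge\Theta_j
\]
are nonnegative. They increase with $r$, since each consecutive difference is the integral of $d\varphi\wedge d_1\varphi$ against a positive form. The last of them equals $\binom njS$. All the measures involved have mass $\binom nj$, so
\begin{equation}\label{eq energy bound}
0\leq\mathscr E_j(s)\leq\tbinom njS\leq CK .
\end{equation}

For our choice of $a$ we have $q(a)=1$, and $a_0=\sinh(s-t)$ at time $t$. Integrating \eqref{eq variation} yields
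\[
\mathscr E_j(s)=\mathscr E_j([\omega(s)],0)+\sum_{i=1}^j\lambda_{ij}G_i(s),\qquad G_i(s)=\int_0^s\sinh^{2i+1}(s-t)\,N_i(x(t))\,dt .
\]
The first term on the right is a combination of the functions $e^{ms}$ with $m$ odd and $|m|\leq2j+1$. Since the system is triangular, $G_j$ is a combination of these exponentials plus a universal combination of $\mathscr E_1,\dots,\mathscr E_j$. The operator $\prod_{i=0}^j\bigl(\partial_s^2-(2i+1)^2\bigr)$ kills the exponentials, and it sends $G_j$ to $(2j+1)!\,N_j(x(s))$. Hence
\[
W(x(s))=\sum_jD_j\mathscr E_j(s)
\]
for differential operators $D_j$ with constant coefficients depending only on $n$. Multiply by a nonnegative cutoff function and integrate by parts. The proposition follows from \eqref{eq energy bound} and $W\geq0$.
\end{proof}

\subsection{Tilted slices}\label{sect tilt}
For the rest of this section we work in Setup \ref{setup}. Fix a slice $T\subset L_\R$ defined over $\Q$, with hyperbolic space $\HH$ and a base point $o\in\HH$. Let $\Gamma\subset\Mon$ be the subgroup which acts trivially on $T^\perp$ and preserves $\HH$. It is an arithmetic lattice in the isometry group of $\HH$, and its cusps are the rational isotropic lines of $T$.

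If $X$ is singular, then $T$ itself does not parametrize smooth metrics. For $w\in T\setminus\{0\}$ with $q(w)\geq0$, let $R_w\in\SO(\Lambda_\R)$ be the exponential of the endomorphism $y\mapsto q(y,w)\kappa-q(y,\kappa)w$. For $a\in T$ we have
\begin{equation}\label{eq tilt}
R_wa=a+q(a,w)(\alpha\kappa+\alpha' w),
\end{equation}
where $\alpha\geq1$ and $\alpha'$ are scalars which stay bounded as $w\to0$. Let $W_w(x)$ be the value at $R_wx$ of the function $W$ of the slice $R_wT$. Since monodromy only changes the marking,
\begin{equation}\label{eq equivariance}
W_{\gamma w}(\gamma x)=W_w(x)\qquad(\gamma\in\Gamma).
\end{equation}

On any given compact subset of $\HH$, the function $W_w$ is defined for all small $w$. Indeed, by local finiteness and \eqref{eq star}, a class $\delta\in\MBM$ orthogonal to $R_wP_x$ would have to lie in $L^\perp$. By \eqref{eq tilt}, the vector $w$ would then be orthogonal to $P_x$. This contradicts $q(w)\geq0$.

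Let $\Pi\subset T$ be a plane of signature $(1,1)$ containing $w$. Orient $\sigma=\Pi^\perp\cap T$ so that $q(\cdot,w)$ is positive on $C_\sigma\cap\Pi$. Parametrize the vectors of square one in $C_\sigma\cap\Pi$ as $a(t)$, in such a way that $x(t)=a'(t)$ is the geodesic $\Pi\cap\HH$.

\begin{lemma}\label{lemma tilt}
Suppose that $a(t_0\pm\tau)$ lie in the interior of a cone spanned by two classes of $\Pi$ which have smooth semipositive representatives on $Y_\sigma$. Suppose that the resulting representatives of $a(t_0\pm\tau)$ are at most $K\omega_*$. Then
\[
\limsup_{\eps\to0^+}W_{\eps w}(x(t_0))\leq CK,
\]
with $C$ as in Proposition \ref{prop energy}.
\end{lemma}

\begin{proof}
The isometry $R_{\eps w}$ fixes $\sigma$. Choose a K\"ahler class $k=a(t_0)+c\kappa$ on $Y_\sigma$ with $c>0$. By \eqref{eq tilt}, we have $R_{\eps w}a(t)=a_\eps(t)+\lambda_\eps(t)k$, where $a_\eps(t)\in\Pi$ tends to $a(t)$ and $\lambda_\eps(t)>0$ tends to zero. So for $|t-t_0|\leq\tau$ and small $\eps$, these classes are K\"ahler on $Y_\sigma$. They have semipositive representatives converging to the given ones. Apply Proposition \ref{prop energy} to the slice $R_{\eps w}T$, and then use Harnack's inequality.
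\end{proof}

To apply this uniformly in $w$, we need a uniform form of the openness of the K\"ahler cone of a singular variety.

\begin{lemma}\label{lemma cech}
Let $\mathscr Y\to\mathscr X\subset\P^m\times D$ be a family of contractions of irreducible symplectic manifolds over a disk, with $\mathscr X$ locally trivial. Let $\theta_z$ be the pullback of the Fubini--Study form to $\mathscr Y_z$, and fix a norm on $H^2(\mathscr X_0,\R)$. After shrinking $D$, there is a constant $C$ with the following property. Every $a\in H^2(\mathscr X_0,\R)$ which is of type $(1,1)$ on $\mathscr Y_z$ has a smooth representative lying between $-C\|a\|\theta_z$ and $C\|a\|\theta_z$.
\end{lemma}

\begin{proof}
Shrink $D$, and choose a finite Stein cover of $\mathscr X$ on which the classes $a$ are represented by real \v Cech cocycles $c(a)$, depending linearly on $a$. The fibers have rational singularities, so $h^2(\mathscr X_z,\sO)=1$. By Grauert's theorem, $H^2(\mathscr X,\sO)$ is generated over $\sO(D)$ by a cocycle $\zeta$ whose class is nonzero on every fiber. Hence
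\[
c(a)=\lambda_a\zeta+\check\delta b(a),
\]
where $\lambda_a\in\sO(D)$ and the holomorphic $1$-cochain $b(a)$ can be chosen linear in $a$.

If $a$ is of type $(1,1)$ at $z$, then $\lambda_a(z)=0$, so $\operatorname{Im}b(a)$ is a cocycle of pluriharmonic functions on $\mathscr X_z$. Take a partition of unity $\chi_j$ and put $f_i=\sum_j\chi_j\operatorname{Im}b_{ij}(a)$. The forms $\sqrt{-1}\,\partial\bar\partial f_i$ glue on $\mathscr Y_z$ and represent a fixed nonzero multiple of $a$. The $f_i$ are linear in $a$, and locally they are restrictions of smooth functions on $\P^m\times D$. The bound over a smaller disk follows by compactness.
\end{proof}

\begin{proposition}\label{prop bounds}
With the notation of Section \ref{sect tilt}, the following hold.
\begin{enumerate}
\item\label{bound thick} There is a constant $C$ such that $\limsup_{\eps\to0^+}W_{\eps w}(o)\leq C$ for all $w\in T\setminus\{0\}$ with $q(w)\geq0$.
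\item\label{bound cusp} If $\Pi\ni w$ is spanned by two rational isotropic vectors, then there is a constant $C$ such that $\limsup_{\eps\to0^+}W_{\eps w}(x(t))\leq Ce^{|t|}$ for all $t$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{bound thick} The set of rays $\R_{>0}w$ is compact, so it suffices to treat all $w$ near a given $w_0$. Choose a rational positive class $h\in T$ such that $q(h,w_0)>0$ and $\langle h,w_0\rangle$ has signature $(1,1)$. For $w$ near $w_0$, take $\Pi=\langle h,w\rangle$. The resulting periods $\sigma$ lie in a small disk $D\subset\Omega_T\cap h^\perp$ around the period $\sigma_0$ belonging to $w_0$.

By Lemma \ref{lemma chamber}, the class $h$ is nef and big on $Y_{\sigma_0}$, and the contraction it defines contracts only curves annihilated by $L$. By Theorem \ref{theorem known}\eqref{known deform}, this contraction deforms over $D$. A multiple of $h$ embeds the family of targets in $\P^m\times D$. Lemma \ref{lemma cech} now shows that every class of $\Pi$ within a fixed distance of $h$ has a semipositive representative on $Y_\sigma$, with a bound uniform in $\sigma\in D$.

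Choose the forms $\omega_*$ in a smooth family over $D$. Lemma \ref{lemma tilt} bounds $\limsup W_{\eps w}$ at the point of $\Pi\cap\HH$ orthogonal to $h$, uniformly in $w$. These points stay in a compact set, so Harnack's inequality gives the bound at $o$.

\eqref{bound cusp} We have $a(t)=e^tb_++e^{-t}b_-$, where the $b_\pm$ are nef on $Y_\sigma$ and proportional to rational classes. By Theorem \ref{theorem known}\eqref{known syz} they have smooth semipositive representatives. Apply Lemma \ref{lemma tilt} with $\tau=1$ and a fixed form $\omega_*$.
\end{proof}

\section{Vanishing and torus quotients}\label{sec torus}

In this section we show that the bounds just obtained force $W$ to vanish in the limit, and we deduce that $X$ is a torus quotient. We begin with a Liouville theorem.

\begin{lemma}\label{lemma liouville}
Let $\Gamma$ be a lattice in the isometry group of $\HH$, and let $F\geq0$ solve $\Delta_\HH F=15F$ on all of $\HH$. Suppose that $F$ is bounded on the orbit $\Gamma o$. Suppose also that, for each cusp, $F=O(e^t)$ along some unit speed ray ending at that cusp. Then $F=0$.
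\end{lemma}

\begin{proof}
Identify $\partial\HH$ with the sphere of isotropic vectors $\xi$ satisfying $q(o,\xi)=-1$. Since $15=5(5-2)$, the Poisson representation of positive eigenfunctions \cite[Theorem 2.11]{Su87} gives a finite positive measure $\nu$ with
\[
F(x)=\int_{\partial\HH}|q(x,\xi)|^{-5}\,d\nu(\xi).
\]
Let $x_t$ be the ray from $o$ to $\xi$. For $\xi'$ in the spherical ball $B(\xi,e^{-t})$ we have $|q(x_t,\xi')|\leq2e^{-t}$. Hence
\[
\nu\bigl(B(\xi,e^{-t})\bigr)\leq32\,e^{-5t}F(x_t).
\]
If $\xi$ is not a cusp, then the ray returns to within a bounded distance of $\Gamma o$ at arbitrarily large times. If $\xi$ is a cusp, then the ray stays within a bounded distance of the given one. In both cases Harnack's inequality gives $\liminf e^{-t}F(x_t)<\infty$. Thus $\liminf_{r\to0}r^{-2}\nu(B(\xi,r))=0$ for every $\xi$.

On the other hand, by the Lebesgue--Besicovitch differentiation theorem, $r^2/\nu(B(\xi,r))$ has a finite limit for $\nu$-almost every $\xi$. Therefore $\nu=0$.
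\end{proof}

\begin{theorem}\label{theorem series}
Let $T\subset\Lambda_\R$ be a rational slice which is not orthogonal to any MBM class, and let $\Sigma\subset\HH$ be its set of walls. Then there are constants $c_y\geq0$ such that
\[
W(x)=\sum_{y\in\Sigma}c_y\,\frac{e^{-4d(x,y)}}{\sinh d(x,y)}\qquad(x\in\HH^\circ).
\]
\end{theorem}

\begin{proof}
Each MBM class determines at most one wall, so $\Sigma$ is closed and countable, hence polar. The nonnegative solution $W$ therefore extends across $\Sigma$ as a supersolution. The Green function of $15-\Delta_\HH$ is $e^{-4d}/(4\pi\sinh d)$. The Riesz decomposition thus expresses $W$ as a sum of the stated form plus a solution $F$ on all of $\HH$, with $0\leq F\leq W$. By uniqueness, $F$ is invariant under the lattice $\Gamma$ defined as in Section \ref{sect tilt}.

Given a cusp, choose a geodesic which ends there and misses $\Sigma$. Along it we have $[\omega(t)]=(e^t-e^{-t})b+e^{-t}[\omega(0)]$, where $b$ is nef and proportional to a rational class. Theorem \ref{theorem known}\eqref{known syz}, Proposition \ref{prop energy} and Harnack's inequality give $F(x(t))=O(e^t)$. By Lemma \ref{lemma liouville}, $F=0$.
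\end{proof}

\subsection{Flat metrics}
We return to Setup \ref{setup}. A rational quadratic space is \emph{anisotropic} if it has no nonzero rational isotropic vector. Call $\sigma\in\Omega_L$ \emph{admissible} if $\sigma=\Pi^\perp\cap T$ for rational data $w\in\Pi\subset T\subset L_\R$ such that
\begin{itemize}
\item $T$ has signature $(3,1)$;
\item $w$ is positive and $w^\perp\cap T$ is anisotropic;
\item $\Pi$ is an anisotropic plane of signature $(1,1)$.
\end{itemize}

\begin{lemma}\label{lemma dense}
Admissible periods are dense in $\Omega_L$.
\end{lemma}

\begin{proof}
The set of admissible periods is invariant under $\SO(L)$. This group is dense in $\SO(L_\R)$, which acts transitively on $\Omega_L$. So it suffices to find one admissible period.

Choose any $T$. If $T$ is anisotropic, any rational positive $w$ will do. Otherwise $T$ is the sum of a rational hyperbolic plane and a positive definite plane. Choose a positive rational number $c$ which the definite plane does not represent. In the hyperbolic plane, take $w\neq0$ orthogonal to a vector of square $-c$. Then $w$ is positive and $w^\perp\cap T$ is anisotropic.

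Finally, the negative values of the indefinite ternary form $w^\perp\cap T$ lie in infinitely many square classes. So we can choose a negative vector $y$ in it for which $-q(y)q(w)$ is not a square, and take $\Pi=\langle w,y\rangle$.
\end{proof}

\begin{proposition}\label{prop flat}
Let $\sigma$ be admissible, and let $Y_\sigma\to X_\sigma$ be the contraction defined by a rational class in $C_\sigma\cap\Pi$. Then $X_\sigma$ is a torus quotient.
\end{proposition}

\begin{proof}
After changing the sign of $w$ if necessary, we are in the situation of Section \ref{sect tilt}. By Lemma \ref{lemma chamber}, all rational classes in $C_\sigma\cap\Pi$ define the same contraction. Hence every $a(t)$ is the pullback of an ample real class on $X_\sigma$. Let $U\subset Y_\sigma$ be the complement of the exceptional locus. Since the contraction is crepant, $U\cong X_\sigma^\reg$.

\emph{Step 1: $W_{\eps w}\to0$ locally uniformly.}
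By Proposition \ref{prop bounds}\eqref{bound thick} and Harnack's inequality, every sequence $\eps\to0$ has a subsequence along which $W_{\eps w}$ converges locally uniformly. The limit is a solution $F\geq0$ of $\Delta_\HH F=15F$ on all of $\HH$. By \eqref{eq equivariance} we have $W_{\eps w}(\gamma o)=W_{\eps\gamma^{-1}w}(o)$, so the same proposition bounds $F$ on $\Gamma o$.

Let $\xi\in T$ be a nonzero rational isotropic vector. Then $q(\xi,w)\neq0$, so $\langle\xi,w\rangle$ is spanned by two rational isotropic vectors. Proposition \ref{prop bounds}\eqref{bound cusp}, applied to this plane, gives $F=O(e^t)$ along a ray ending at $\xi$. By Lemma \ref{lemma liouville}, $F=0$.

\emph{Step 2: the limit metrics depend linearly on their class.}
Let $\omega_\eps(t)$ be the Ricci-flat form on $Y_\sigma$ in the class $R_{\eps w}a(t)$. When K\"ahler classes tend to a nef and big class, their Ricci-flat forms converge smoothly outside its null locus to a K\"ahler form which depends only on the limit class; see \cite[Theorem 1.1]{To09} and \cite[Theorem 1.6]{CT15}. Thus $\omega_\eps(t)$ converges on $U$ to a K\"ahler form $\omega_0(t)$.

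By Lemma \ref{lemma geodesic}, $\omega_\eps''-\omega_\eps=dd_1\psi_\eps$. For a fixed Ricci-flat metric $g_*$ on $Y_\sigma$, the Cauchy--Schwarz inequality gives
\[
\Bigl(\int|d\psi_\eps|_{g_*}\,\mu\Bigr)^2\leq\int|d\psi_\eps|^2_{g_\eps}\,\mu\cdot\int\tr_{g_*}(g_\eps)\,\mu .
\]
The last factor is cohomological, hence bounded. The first factor on the right tends to zero by \eqref{eq positive} and Step 1. So $\omega_\eps''-\omega_\eps\to0$ as currents, locally uniformly in $t$. It follows that
\[
\omega_0(t)=e^t\alpha_++e^{-t}\alpha_-
\]
for smooth $(1,1)$-forms $\alpha_\pm$ on $U$. Letting $t\to\pm\infty$ shows that they are semipositive.

The eigenvalues of $\omega_0(t)$ relative to $\omega_0(0)$ have the form $\lambda e^t+(1-\lambda)e^{-t}$ with $0\leq\lambda\leq1$. Their product is one, because the volume form does not depend on $t$. Each of them is log-convex in $t$, and strictly so unless $\lambda\in\{0,1\}$. Hence only these two values occur. We obtain an orthogonal splitting $T_U=\mathscr V_+\oplus\mathscr V_-$ into complex subbundles of rank $n$, on which the metric scales by $e^{\pm t}$.

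\emph{Step 3: the limit metrics are flat.}
Since $\Pi$ is anisotropic, Pell's equation gives an element of $\Mon$ which acts trivially on $\Pi^\perp$ and sends $a(t)$ to $a(t+\ell)$ for some $\ell>0$. It fixes $\sigma$ and $\kappa$, so it preserves the K\"ahler cone of $Y_\sigma$. It is therefore induced by a symplectic automorphism $f$. This automorphism preserves $U$ and $\mu$, and $f^*\omega_0(t)=\omega_0(t+\ell)$. Thus $f$ preserves $\mathscr V_\pm$ and multiplies lengths in them by $e^{\pm\ell/2}$, where lengths are measured with $\omega_0(0)$.

Let $P$ be the projection onto $\mathscr V_+$. Then $\bar\partial P$ is an $f$-invariant tensor with three indices. Each of its components $Q$ with respect to the splitting satisfies $|Q|\circ f=e^{m\ell/2}|Q|$ for an odd integer $m$. Since $\mu$ is a finite invariant measure, Poincar\'e recurrence forces $Q=0$. So the splitting is holomorphic. Being also orthogonal, it is parallel, and $U$ is locally a Riemannian product.

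The same recurrence argument shows that the symplectic form vanishes on $\mathscr V_+$ and on $\mathscr V_-$. As the symplectic form is parallel, it identifies $\mathscr V_-$ with $\mathscr V_+^*$ as bundles with connection. On a product, the curvature of $\mathscr V_+$ is a $2$-form along $\mathscr V_+$, and that of $\mathscr V_-$ is a $2$-form along $\mathscr V_-$. Both must therefore vanish.

Hence the tangent bundle of $X_\sigma^\reg$ is flat. A projective klt variety with this property is a torus quotient by \cite[Corollary 1.16]{GKP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro mbm}]
We are in Setup \ref{setup}. Let $\mathscr Y\to\mathscr X$ be the deformation of $\pi$ over a small ball $S\subset\Omega_L$. By Lemma \ref{lemma dense}, $S$ contains an admissible period $\sigma$. The maps $Y_\sigma\to\mathscr X_\sigma$ and $Y_\sigma\to X_\sigma$ contract the same curves. So $\mathscr X_\sigma$ is a torus quotient $A/G$ by Proposition \ref{prop flat}.

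A proper locally trivial family over a ball is topologically trivial, compatibly with the regular loci: one glues the local lifts of vector fields with a partition of unity. Hence the $G$-cover of $\mathscr X_\sigma^\reg$ extends over $\mathscr X^\reg$, and then by normalization to a finite cover $\mathscr A\to\mathscr X$. Over each product chart of $\mathscr X$ this cover is again a product. Therefore $\mathscr A\to S$ is smooth. Its fiber over $X$ is a projective manifold with trivial canonical bundle which is diffeomorphic to $A$. By the Beauville--Bogomolov decomposition, it is an abelian variety.
\end{proof}

\section{Maximal contractions}\label{sec contractions}

It remains to turn MBM classes into contractions. In this section $\pi:Y\to X$ is an arbitrary contraction of some $Y\in\gothN$. We put $L_0=H^2(X,\Q)$ and let $\kappa\in L_0^\perp$ be the projection of an ample class of $Y$. Two contractions are \emph{deformation equivalent} if they are joined by a chain of families in which the targets deform locally trivially.

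\begin{lemma}\label{lemma face}
If $h$ is ample on $X$, then every $\delta\in\MBM$ which is of type $(1,1)$ on $Y$ and orthogonal to $h$ is orthogonal to $H^2(X,\Q)$.
\end{lemma}

\begin{proof}
The class $\delta$ does not change sign on the nef cone of $Y$. This cone contains a neighborhood of $h$ in $\mathrm{NS}(X)_\R$, so $\delta$ vanishes on $\mathrm{NS}(X)$. It also vanishes on the transcendental lattice.
\end{proof}

Assume for the moment that $b_2(X)\geq4$ and $b_2(Y)\geq5$. Consider the connected manifold of pairs $(\sigma,a)$, where $\sigma\in\Omega_{L_0}$ and $a\in L_{0,\R}$ lies in the positive cone of $\sigma$. Let $\mathscr C$ be the set of pairs such that every MBM class orthogonal to $\sigma$ and $a$ lies in $L_0^\perp$. Its complement is a locally finite union of submanifolds of codimension three, so $\mathscr C$ is open and connected.

For $(\sigma,a)\in\mathscr C$, let $Y_{\sigma,a}\in\gothN$ be the manifold with period $\sigma$ on which $a+\eps\kappa$ is K\"ahler for small $\eps>0$. All classes of $L_{0,\R}\cap\sigma^\perp$ near $a$ are nef on it. If $a$ is rational, it therefore defines a contraction $\pi_{\sigma,a}$ of $Y_{\sigma,a}$, which contracts exactly the curves annihilated by $L_0$. By Lemma \ref{lemma face}, $\pi$ is of this form. For $b_2(X)>4$ the next lemma follows from \cite[Section 5]{BL21}; we give an argument which also covers $b_2(X)=4$.

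\begin{lemma}\label{lemma connected}
All the contractions $\pi_{\sigma,a}$ are deformation equivalent.
\end{lemma}

\begin{proof}
Fix a rational class $a$. The possible periods $\sigma$ form the complement of a locally finite union of divisors in a connected domain. By Theorem \ref{theorem known}\eqref{known deform}, the deformation class of $\pi_{\sigma,a}$ thus depends only on $a$.

Now take any $(\sigma,a)\in\mathscr C$. Choose a small negative vector $y\in L_{0,\R}$ orthogonal to $\sigma$ and $a$, and a rational class $b$ very close to $a+y$. For every rational $a'$ close enough to $a$, there is a period $\sigma'$ near $\sigma$ which is orthogonal to $a'$ and $b$. The segment from $(\sigma',a')$ to $(\sigma',b)$ lies in $\mathscr C$, so $\pi_{\sigma',a'}=\pi_{\sigma',b}$. Hence all rational classes near $a$ give the same deformation class. The lemma follows because $\mathscr C$ is connected.
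\end{proof}

\begin{proof}[Proof of Theorem \ref{intro main}]
If $b_2(X)=3$, there is nothing to prove. Suppose next that $b_2(X)=b_2(Y)=4$. Then $X=Y$ is smooth and simply connected, so it is not a torus quotient. By Theorem \ref{intro mbm} there is a class $\delta\in\MBM$. Choose a nonzero rational $h\in\delta^\perp$, and let $\sigma=\langle\delta,h\rangle^\perp$, suitably oriented. Then $h$ is nef and big but not ample on some point of $\gothN$ over $\sigma$. It defines a contraction onto a variety with $b_2=3$.

We may now assume that $b_2(X)\geq4$ and $b_2(Y)\geq5$. Among the negative definite subspaces of $\Lambda_\Q$ which are spanned by $L_0^\perp$ and some MBM classes, choose a maximal one, say $K$. Put $L=K^\perp\subset L_0$. By maximality, no MBM class has a projection of negative square to $L$.

Choose a rational positive $h\in L$, and a period $\sigma\in\Omega_L$ whose positive cone contains $h$. The MBM classes orthogonal to $\sigma$ and $h$ are exactly the finitely many which lie in $K$. Choose a rational $y\in K\cap L_0$ which is not orthogonal to any of them, except to those in $L_0^\perp$. For small rational $\eps>0$, put $a=h+\eps y$. Then $(\sigma,a)\in\mathscr C$. By Lemma \ref{lemma connected}, the contraction $\pi'=\pi_{\sigma,a}:Y'\to X'$ is deformation equivalent to $\pi$. In particular $H^2(X',\Q)=L_0$.

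By local finiteness, all classes of $L_\R\cap\sigma^\perp$ near $h$ lie in the closure of the K\"ahler cone of $Y'$. So $h$ defines a contraction $Y'\to Z$ whose contracted curves are those annihilated by $L$. It factors through $X'$, and $L\subset H^2(Z,\Q)\subset L_0$. By Lemma \ref{lemma face}, $H^2(Z,\Q)$ is orthogonal to $\MBM\cap K$. Hence $H^2(Z,\Q)=L$, and $Z$ has no MBM class. By Theorem \ref{intro mbm}, $Z$ is rigid or a torus quotient.
\end{proof}

\begin{proof}[Proof of Corollary \ref{intro smooth}]
Deform to a projective manifold and apply Theorem \ref{intro main} to the identity map. The codimension in question is $b_2(Z)$. Suppose that $Z=A/G$. The representation $V=H^{1,0}(A)$ of $G$ has a unique invariant alternating form up to scale, and this form is nondegenerate. So $V$ is either irreducible or the sum of an irreducible representation and its dual. Therefore $h^{1,1}(Z)=\dim\operatorname{End}_G(V)$ is $1$, $2$ or $4$.
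\end{proof}

\end{document}
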